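\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\db}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Bo}{B}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=1cm}

\begin{document}
\title{On cube-exchangeable probability measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1985 Aldous asked for the structure of random fields on the infinite discrete cube whose law is invariant under the isometries of the cube. The known structure theorems all assume further symmetries. We prove one for the whole class. Every such field can be sampled in three stages. First one samples \emph{waves}, which are random functions belonging to the non-zero spectrum of the adjacency operator. Next one repeatedly chooses a uniform point in a coset in a compact abelian group, the coset being determined by the earlier choices. Finally one samples the vertices independently. The second stage is governed by a filtered group of symmetries, which acts on its first $r$ steps as an $r$-step nilpotent group. The waves themselves are not classified. We also prove an entropy gap: describing the field on an $n$-dimensional face to a fixed accuracy takes either a constant multiple of $2^n$ bits, or at most $c^n$ bits with $c<2$. Lastly, we show that a representation suggested by Austin does not exist in general.
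\end{abstract}
\maketitle

\section{Introduction}

\noindent Throughout, $\Bo$ is a standard Borel space. When a group $\Gamma$ permutes a countable set $T$, we write $\Pr^\Gamma(\Bo^T)$ for the set of $\Gamma$-invariant probability measures on $\Bo^T$. Exchangeability theory seeks to derive all these measures from a few sampling procedures. The model results are de Finetti's theorem and the theorems of Aldous, Hoover and Kallenberg on arrays; see \cite{Aldous,Ka}.

Let $V=\mb F_2^\omega$ be the space of finitely supported binary sequences, with basis $e_1,e_2,\dots$ and Hamming weight $|v|$. We regard $V$ as the increasing union of the cubes $\db n=\{0,1\}^n$. Let $\Aut(V)$ be the group generated by the translations and the finitary permutations of coordinates. The measures in $\Pr^{\Aut(V)}(\Bo^V)$ are called \emph{cube-exchangeable}. The problem of describing them was posed by Aldous in \cite[\S16]{Aldous}. Austin proved that they form a Poulsen simplex, and deduced that they have no representation by independent variables of the classical kind \cite{Austin}; see also \cite{Ib}.

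The positive results obtained since then concern measures with more symmetry. Candela and Szegedy \cite{CS} used nilspaces to describe the measures whose marginals agree on all subcubes of a given dimension, including those that are not faces. Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGS} made this explicit for the measures invariant under $\Aff(V)=\bigcup_n\Aff(\mb F_2^n)$. The purpose of this paper is to treat Aldous's original class. We begin with three examples.

\begin{example}\label{ex:walk}
Let $x$ be uniform in a compact abelian group, and let $h_1,h_2,\dots$ be independent samples from a symmetric measure $\theta$ on it. The law of $X_v=x+\sum_i v_ih_i$ is cube-exchangeable. These are Aldous's random walk models, and he asked whether they have a role in a general representation (see \cite[\S5.1]{Austin}). For a function $f$ on the group, the law of $(f(X_v))_v$ records the Gowers norms of $f$ with steps drawn from $\theta$. Thus cube-exchangeable measures serve as limit objects for functions on arbitrary abelian Cayley graphs.
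\end{example}

\begin{example}\label{ex:quad}
Let $X_v=a+\sum_i a_iv_i+\sum_{i<j}a_{ij}v_iv_j\in\mb F_2$. Here $(a_{ij})$ is any exchangeable random graph, and $a,a_1,a_2,\dots$ are independent fair bits, independent of the graph. Compare \cite[Example 16.20]{Aldous}.
\end{example}

\begin{example}\label{ex:gauss}
For $0<\rho<1$, let $X$ be the centred Gaussian field with covariance $\E X_vX_w=\rho^{|v-w|}$. It is a random eigenfunction of the cube: the average of $X$ over the neighbours of $v$ equals $\rho X_v$.
\end{example}

Our main result says that the mechanisms seen in these examples, together with independent noise, produce every cube-exchangeable measure. From now on $\Gamma$ is either $\Aut(V)$ or $\Aff(V)$. The first group is our subject, and the second is carried along for comparison.

Suppose that $\Gamma$ acts on a standard probability space, preserving the measure. A \emph{process} is a family $(X_v)_{v\in V}$ of random variables in a standard Borel space with $\gamma X_v=X_{\gamma v}$ for all $\gamma\in\Gamma$. The action is a \emph{system} if some process generates its $\sigma$-algebra. A \emph{factor} is a $\Gamma$-invariant sub-$\sigma$-algebra. We write $T_v$ for the operator of translation by $v$, and $T_n$ for $T_{e_n}$. In every system the operators $T_n$ converge weakly on $L^2$ to a self-adjoint contraction $Q$, the average over neighbours.

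\begin{defn}
A \emph{wave} is a function in $(\ker Q)^\perp$.
\end{defn}

\noindent On $\db n$, averaging over neighbours multiplies the characters of weight $\ell$ by $1-2\ell/n$. Informally, then, $f$ is a wave if the Fourier weight of the random function $v\mapsto T_vf$ avoids the weights $(\frac12+o(1))n$, where almost all the characters lie.

\begin{defn}\label{def:haar}
Let $\Y\subset\Z$ be factors. We call $\Z$ an \emph{abelian Haar extension} of $\Y$ if there are a compact metrizable abelian group $U$, on which $\Gamma$ acts by continuous automorphisms, and an equivariant $U$-valued random variable $\xi$, with the following properties: $\Z=\Y\vee\sigma(\xi)$, and the conditional law of $\xi$ given $\Y$ is almost surely the Haar measure on a coset of a closed subgroup of $U$.
\end{defn}

\noindent In other words, $\xi$ is a uniformly random solution of a system of linear equations that is read off from $\Y$. In Example \ref{ex:walk} the bounded functions of the $h_i$ are waves, and adding $x$ is an abelian Haar extension. In Example \ref{ex:quad} the $a_{ij}$ are waves, and two abelian Haar extensions supply first the $a_i$ and then $a$. In Example \ref{ex:gauss} the $X_v$ are themselves waves.

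\begin{theorem}\label{thm:main}
Let $\mu\in\Pr^\Gamma(\Bo^V)$. There exist a system containing a process $X$ of law $\mu$, factors $\Z_0\subset\Z_1\subset\cdots$, and countable groups $G_1\ge G_2\ge\cdots$ of measure-preserving automorphisms commuting with $\Gamma$, such that the following statements hold.
\begin{enumerate}
\item The factor $\Z_0$ is generated by the waves.
\item For every $r\geq0$, the factor $\Z_{r+1}$ is an abelian Haar extension of $\Z_r$.
\item We have $[G_r,G_s]\le G_{r+s}$ for $r,s\geq1$, and $\Z_r$ is the $\sigma$-algebra of $G_{r+1}$-invariant sets for $r\geq0$.
\item The variables $X_v$ are conditionally independent given $\Z_\infty=\bigvee_r\Z_r$. In particular, if $m_v$ is the conditional law of $X_v$ given $\Z_\infty$, then
\begin{equation}\label{eq:rep}
\mu=\E\prod_{v\in V}m_v .
\end{equation}
The marginal of \eqref{eq:rep} on $\db k$, $k\ge1$, is unchanged if we condition on $\Z_{k-1}$ in place of $\Z_\infty$.
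\end{enumerate}
\end{theorem}

By (iii), the $r$-step nilpotent group $G_1/G_{r+1}$ acts on $\Z_r$, and it acts ergodically on the fibres over $\Z_0$. Theorem \ref{thm:main} is thus of the same type as the structure theorems of Host and Kra \cite{HK} and Ziegler \cite{Zi}, with waves in the place of invariant functions. For $\Gamma=\Aff(V)$ the waves are exactly the translation-invariant functions, and in that case \cite{CS,CGS} give a more explicit tower.

The structured factor in \eqref{eq:rep} is exponentially small in the sense of information, and this leads to a statement about the process alone. For a $[0,1]$-valued process $X$, let $R(n,\varepsilon)$ be the least value of $\log|C|$ over finite sets $C\subset\mb R^{\db n}$ satisfying
\[
\E\min_{y\in C}2^{-n}\sum_{v\in\db n}(X_v-y_v)^2\le\varepsilon^2 .
\]

\begin{theorem}\label{thm:gap}
Every cube-exchangeable $[0,1]$-valued process satisfies exactly one of the following statements.
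\begin{enumerate}
\item There are $\varepsilon,a>0$ such that $R(n,\varepsilon)\ge a2^n$ for all large $n$.
\item For every $\varepsilon>0$ there is $c<2$ such that $R(n,\varepsilon)\le c^n$ for all large $n$.
\end{enumerate}
\end{theorem}

One might hope that groups alone suffice. A function $g$ from $V$ to an abelian group has a unique expansion
\begin{equation}\label{eq:mob}
g_v=\sum_{\alpha\subset\mb N\text{ finite}}u_\alpha\prod_{i\in\alpha}v_i .
\end{equation}
Call $u^{(k)}=(u_\alpha)_{|\alpha|=k}$ its \emph{$k$-th layer}. In Examples \ref{ex:walk} and \ref{ex:quad} the layers are independent. Austin asked in \cite[\S5.1]{Austin} whether every cube-exchangeable measure is a coordinatewise image of one with independent layers. The answer is negative.

\begin{theorem}\label{thm:austin}
Let $g$ be a cube-exchangeable process with independent layers and values in a compact metrizable abelian group $U$. There is no Borel map $f:U\to\mb R$ such that $(f(g_v))_v$ has the law of Example \ref{ex:gauss}.
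\end{theorem}

Let us indicate the method. The work in \cite{CS,CGS} rests on the conditional independence axiom for cubic couplings, and in that setting $Q$ is a projection. In Aldous's setting $Q$ can have any eigenvalue in $[-1,1]$, and the argument that produces a nilspace is unavailable. We work with symmetries instead. We show that an automorphism fixes $\Z_r$ exactly when it can be applied to a single face of codimension $r+1$ without changing the measure. Intersecting two faces then gives the commutator relation, as it does for the face transformations of Host and Kra \cite{HK}. A system may have no automorphisms at all, so we enlarge it until each $\Z_r$ is the fixed algebra of its stabilizer. This step combines Austin's sated extensions \cite{AustinSated} with the back-and-forth method of model theory. The compact groups come from modules of finite rank, in the manner of Furstenberg \cite{Fu} and Zimmer \cite{Zimmer}.

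The paper is organized as follows. Section \ref{sec:prelim} introduces the face operators and gives further examples. Section \ref{sec:factors} defines the factors $\Z_r$ and proves conditional independence. Section \ref{sec:faces} proves the commutator relation, and Section \ref{sec:ext} constructs the extension. Theorems \ref{thm:main}, \ref{thm:gap} and \ref{thm:austin} are proved in Sections \ref{sec:main}, \ref{sec:gap} and \ref{sec:austin} respectively.

Finally, we state what is not achieved. Theorem \ref{thm:main} describes a measure relative to its waves, and it falls short of a parametrization of all cube-exchangeable measures. Subsection \ref{subsec:ex} shows why no short list of systems generated by waves can be expected. Moreover, the extension that we use may contain more waves than the original system. We do not know whether it can be avoided, nor whether for $\Gamma=\Aut(V)$ the Haar extensions can always be absorbed into the waves of a larger system.

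\section{Measure-theoretic preliminaries}\label{sec:prelim}

\subsection{Embeddings and extensions}\hfill\\
We work modulo null sets. An \emph{embedding} is a measure-preserving homomorphism of measure algebras, identified with the multiplicative isometry that it induces on $L^2$. An \emph{automorphism} is an embedding of a space onto itself. These maps are not assumed to commute with $\Gamma$ unless they are called \emph{equivariant}. If a system $\Omega$ is equivariantly embedded in a system $\Omega'$, we write $\Omega\subset\Omega'$, and call $\Omega$ a \emph{subsystem} and $\Omega'$ an \emph{extension}.

We use two standard constructions. First, an increasing sequence of systems generates a system. Second, let $\varphi:\mc A\to\mc B$ be an equivariant isomorphism between two factors of $\Omega$. The relatively independent joining of two copies of $\Omega$ along $\varphi$ is an extension $\Omega'\supset\Omega$. It comes with an equivariant embedding $\psi:\Omega\to\Omega'$ extending $\varphi$, such that $\Omega$ and $\psi\Omega$ are conditionally independent given $\mc B$. We call this the \emph{amalgam} along $\varphi$.

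\subsection{The face operators}\hfill\\
For $u\in\db k$ and $v\in V$, let $(u,v)\in V$ be their concatenation. For $\gamma\in\Gamma$ define $\gamma^+\in\Gamma$ by $\gamma^+(i,v)=(i,\gamma v)$, where $i\in\{0,1\}$. Let $c_n\in\Gamma$ be the cyclic permutation $e_1\mapsto e_2\mapsto\cdots\mapsto e_n\mapsto e_1$.

\begin{lemma}\label{lem:face}
Let $\Omega$ be a system generated by a process $X$.
\begin{enumerate}
\item The operators $c_n$ and $T_1c_n$ converge strongly to embeddings $\pi_0$ and $\pi_1$, and $\pi_iX_v=X_{(i,v)}$. The images of $\pi_0$ and $\pi_1$ together generate $\Omega$, and $\pi_i\gamma=\gamma^+\pi_i$.
\item The operators $T_n$ converge weakly to $Q=\pi_0^*\pi_1$.
\item The averages $\frac1n\sum_{j\le n}c_j^{-1}$ converge strongly to $\pi_0^*$.
\item The operators $\pi_i$, $\pi_i^*$ and $Q$ commute with equivariant embeddings, and with conditional expectations onto factors.
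\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $v$ and large $n$ we have $c_nv=(0,v)$. So $c_nf$ is eventually constant when $f$ depends on finitely many $X_v$, and (i) follows by density. Statement (ii) follows from $T_n=c_n^{-1}T_1c_n$.

For (iii), let $f$ depend only on $(X_v)_{v\in\db k}$. For $j\ge k$, the function $c_j^{-1}f$ is obtained by replacing the directions $1,2,\dots,k$ with $j,1,\dots,k-1$. By symmetry, the inner products of these functions for distinct $j,j'\geq k$ are all equal. Their averages therefore form a Cauchy sequence, which converges to the weak limit $\pi_0^*f$ of $c_j^{-1}f$.

Statement (iv) holds because all these operators are weak limits of fixed sequences in $\Gamma$.
\end{proof}

For $u\in\db k$ put $\pi_u=\pi_{u_1}\cdots\pi_{u_k}$, so that $\pi_uX_v=X_{(u,v)}$. The images $\pi_u\Omega$ are $2^k$ parallel copies of $\Omega$ inside itself, and together they generate $\Omega$.

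\begin{remark}
If $\Gamma=\Aff(V)$ and $j\le k<n$, some element of $\Gamma$ fixes $\db k$ pointwise and sends $e_n$ to $e_j+e_n$. Hence $T_jQ=Q$ for every $j$, and $Q$ is the projection onto the translation-invariant functions.
\end{remark}

\subsection{More examples of waves}\label{subsec:ex}\hfill\\
Here $\Gamma=\Aut(V)$. Suppose that $\langle T_vf,f\rangle=\rho^{|v|}\|f\|^2$ whenever $|v|\le2$. Then $\langle Qf,f\rangle=\rho\|f\|^2$ and $\|Qf\|^2=\rho^2\|f\|^2$, so $Qf=\rho f$. This applies to Example \ref{ex:gauss}. The next three examples are not used in the proofs.

\begin{example}[Non-abelian random walks]
Let $K$ be a compact metrizable group and $\theta$ a symmetric, conjugation-invariant probability measure on it. Choose independently $x$ uniform in $K$, elements $h_i$ of law $\theta$, and numbers $t_i$ uniform in $[0,1]$. Put $X_v=x\prod_ih_i^{v_i}$, with the factors in increasing order of $t_i$. Translation by $e_j$ replaces $x$ by $xh_j$, replaces $h_j$ by $h_j^{-1}$, and replaces $h_i$ by $h_j^{-1}h_ih_j$ whenever $t_i<t_j$. This preserves the joint law, so $X$ is cube-exchangeable. On functions of $X_0$ the operator $Q$ is convolution with $\theta$. If $\theta(\{1\})>\frac12$ then this convolution is invertible, so the system is generated by waves.
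\end{example}

\begin{example}[Coranks]
Let $A$ be a uniform $n\times n$ matrix over $\mb F_q$. For $v\in\db n$ let $N_v$ count the non-zero vectors in the kernel of $A+\operatorname{diag}(v)$. The joint law of the $N_v$ is invariant under the isometries of $\db n$: we permute coordinates by conjugating $A$, and we flip the $j$-th coordinate by negating the $j$-th row and shifting $A_{jj}$. Counting tuples of kernel vectors by the dimension of their span shows that all moments are bounded in $n$, and that
\[
\E N_v\to1,\qquad \E N_vN_w\to1+(q-1)q^{-|v-w|}.
\]
Every subsequential limit is therefore cube-exchangeable and is generated by the waves $N_v-1$, which have eigenvalue $1/q$. The corank at each vertex has the limiting law familiar from the Cohen--Lenstra heuristics.
\end{example}

\begin{example}[Dilution]
Let $X$ be any cube-exchangeable process. Put $X'_v=X_{(b_iv_i)_i}$, where the $b_i$ are independent bits of mean $\frac13$, independent of $X$. In the system generated by $X'$ we have $\langle Qf,f\rangle\ge\frac13\|f\|^2$, so every function is a wave. Yet $X'$ contains a copy of $X$ on a random infinite face.
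\end{example}

\section{Characteristic factors and conditional independence}\label{sec:factors}

\noindent The following definition is a recursive form of the dual functions of \cite{HK}.

\begin{defn}\label{def:Z}
For a system $\Omega$, let $\Z_{-1}$ be the trivial $\sigma$-algebra. For $r\ge0$, let $\Z_r=\Z_r(\Omega)$ be generated by the functions
\[
\pi_0^*(F\cdot\pi_1h),\qquad F\in L^\infty(\Z_{r-1}),\quad h\in L^\infty(\Omega).
\]
Put $\Z_\infty=\bigvee_r\Z_r$.
\end{defn}

\begin{lemma}\label{lem:Z}
\begin{enumerate}
\item The $\Z_r$ are increasing factors, and $\Z_0$ is generated by the waves.
\item If $\Omega\subset\Omega'$ then $\Z_r(\Omega)\subset\Z_r(\Omega')$. If $\Omega$ is generated by an increasing sequence of subsystems $\Omega_n$, then $\Z_r(\Omega)=\bigvee_n\Z_r(\Omega_n)$.
\item Let $r\geq0$ and let $g_0,g_1$ be bounded. If $\E(g_i|\Z_r)=0$ for some $i$, then $\E(\pi_0g_0\cdot\pi_1g_1|\Z_{r-1})=0$.
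\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lemma \ref{lem:face}(i) gives $\gamma\pi_0^*(F\pi_1h)=\pi_0^*(\gamma^+F\cdot\pi_1\gamma h)$, so each $\Z_r$ is a factor by induction. If $f\in L^\infty(\Z_{r-1})$ then $\pi_0f\in L^\infty(\Z_{r-1})$, and hence $f=\pi_0^*\pi_0f$ is $\Z_r$-measurable. The factor $\Z_0$ is generated by the range of $Q$, whose closure is $(\ker Q)^\perp$.

(ii) Both claims follow by induction from Lemma \ref{lem:face}(iv). For the second, approximate $F$ by $\E(F|\Z_{r-1}(\Omega_n))$ and $h$ by $\E(h|\Omega_n)$.

(iii) Since $T_1$ exchanges $\pi_0$ and $\pi_1$, we may assume that $i=0$. For $F\in L^\infty(\Z_{r-1})$ we have $\int F\,\pi_0g_0\,\pi_1g_1=\int g_0\,\pi_0^*(F\pi_1g_1)=0$.
\end{proof}

\begin{proposition}\label{prop:indep}
Let $r\ge-1$ and $k\geq 0$, and let $g_u$, $u\in\db k$, be bounded functions. Then
\begin{equation}\label{eq:char}
\E\Big(\prod_u\pi_ug_u\,\Big|\,\Z_r\Big)=\E\Big(\prod_u\E(\pi_ug_u|\Z_{r+k})\,\Big|\,\Z_r\Big).
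\end{equation}
Consequently, statement \textup{(iv)} of Theorem \ref{thm:main} holds for every process in every system.
\end{proposition}

\begin{proof}
The operators $\pi_u$ commute with $\E(\cdot|\Z_{r+k})$. By multilinearity it is therefore enough to show that the left side of \eqref{eq:char} vanishes when $\E(g_w|\Z_{r+k})=0$ for some $w$. We induct on $k$, the case $k=0$ being trivial. The product equals $\pi_0H_0\cdot\pi_1H_1$, where $H_i=\prod_{u\in\db{k-1}}\pi_ug_{(i,u)}$. By induction $\E(H_{w_1}|\Z_{r+1})=0$, and Lemma \ref{lem:Z}(iii) completes the step.

Now take $g_u=\phi_u(X_0)$ with $\phi_u$ bounded and Borel, so that $\pi_ug_u=\phi_u(X_u)$. Letting $r\to\infty$ in \eqref{eq:char} and using martingale convergence, we get
\[
\E\Big(\prod_u\phi_u(X_u)\,\Big|\,\Z_\infty\Big)=\prod_u\E(\phi_u(X_u)|\Z_\infty).
\]
This is the conditional independence. The claim about the marginal on $\db k$ is the case $r=-1$.
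\end{proof}

\section{Automorphisms acting on faces}\label{sec:faces}

\noindent Fix a system $\Omega$. For $r\ge0$ let $A_r$ be the group of all automorphisms, equivariant or not, that fix every $\Z_{r-1}$-measurable function. In particular $A_0$ contains every automorphism.

\begin{lemma}\label{lem:partial}
Let $r\ge0$. An automorphism $S$ lies in $A_{r+1}$ if and only if there is $\partial S\in A_r$ with
\begin{equation}\label{eq:partial}
(\partial S)\pi_0=\pi_0S,\qquad(\partial S)\pi_1=\pi_1 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\int F\,\pi_0(Sg)\,\pi_1h=\int g\cdot S^{-1}\pi_0^*(F\pi_1h)$. So, by Definition \ref{def:Z}, $S$ lies in $A_{r+1}$ if and only if
\begin{equation}\label{eq:law}
\int F\,\pi_0(Sg)\,\pi_1h=\int F\,\pi_0g\,\pi_1h
\end{equation}
for all $F\in L^\infty(\Z_{r-1})$ and all bounded $g,h$. If $\partial S$ exists, then \eqref{eq:law} holds because $\partial S$ preserves integrals.

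Conversely, \eqref{eq:law} is an equality of joint distributions. It shows that the rule $F\,\pi_0g\,\pi_1h\mapsto F\,\pi_0(Sg)\,\pi_1h$ extends to an embedding of the $\sigma$-algebra generated by these products. The domain and the image of this embedding both contain $\pi_0\Omega$ and $\pi_1\Omega$. It is therefore an automorphism of $\Omega$, and it has the required properties.
\end{proof}

Note that \eqref{eq:partial} determines $\partial S$ uniquely, independently of $r$.

\begin{proposition}\label{prop:comm}
Let $r,s\ge1$. If $S\in A_r$ and $S'\in A_s$ are equivariant, then $[S,S']\in A_{r+s}$.
\end{proposition}

\begin{proof}
Put $k=r+s$. By Lemma \ref{lem:partial} the automorphism $P=\partial^rS$ is defined. Since $S$ commutes with $\pi_0$ and $\pi_1$, for $u\in\db k$ we have
\[
P\pi_u=\begin{cases}\pi_uS&\text{if }u_1=\cdots=u_r=0,\\ \pi_u&\text{otherwise.}\end{cases}
\]
A permutation $\sigma$ of the first $k$ coordinates satisfies $\sigma\pi_u=\pi_{\sigma u}$. Conjugating $\partial^sS'$ by such a permutation, we obtain an automorphism $P'$ with $P'\pi_u=\pi_uS'$ if $u_{r+1}=\cdots=u_k=0$, and $P'\pi_u=\pi_u$ otherwise. These two faces of $\db k$ meet only at the origin. Hence $R_k=[P,P']$ satisfies the case $j=k$ of the following property:
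\begin{equation}\label{eq:Rj}
R_j\pi_{0^j}=\pi_{0^j}[S,S'],\qquad R_j\pi_u=\pi_u\quad\text{for }u\in\db j\setminus\{0^j\}.
\end{equation}

Suppose that $j\ge1$ and that $R_j\in A_{k-j}$ satisfies \eqref{eq:Rj}. The copies $\pi_w\Omega$, $w\in\db{j-1}$, generate $\Omega$. It follows that $R_j\pi_1=\pi_1$ and that $R_j$ maps $\pi_0\Omega$ onto itself. The equation $R_j\pi_0=\pi_0R_{j-1}$ therefore defines an automorphism $R_{j-1}$, and it satisfies \eqref{eq:Rj} with $j-1$ in place of $j$. By Lemma \ref{lem:partial} we have $R_{j-1}\in A_{k-j+1}$. Starting from $R_k\in A_0$, we arrive at $[S,S']=R_0\in A_k$.
\end{proof}

\section{Extensions with many automorphisms}\label{sec:ext}

\noindent In this section we prove the following result.

\begin{theorem}\label{thm:galois}
Every system has an extension $\Omega$ with a countable group $G\le A_1$ of equivariant automorphisms such that, for every $r\ge0$, the functions invariant under $G\cap A_{r+1}$ are exactly the $\Z_r(\Omega)$-measurable ones.
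\end{theorem}

The difficulty is that $\Z_r$ may grow when we extend the system. The next notion, a variant of Austin's \cite{AustinSated}, ensures that this growth is harmless.

\begin{defn}
A system $\Omega$ is \emph{sated} if $\E(f|\Z_r(\Omega'))=\E(f|\Z_r(\Omega))$ for every extension $\Omega'$, every $r\geq 0$ and every $f\in L^2(\Omega)$.
\end{defn}

\begin{lemma}\label{lem:sated}
Every system has a sated extension.
\end{lemma}

\begin{proof}
We construct systems $\Omega_1\subset\Omega_2\subset\cdots$, starting from the given one, and fix a countable dense subset of each $L^2(\Omega_m)$. At step $n$ we treat a pair $(f,r)$, where $f$ belongs to one of these subsets with $m\le n$. We arrange that every pair is treated infinitely often. We choose $\Omega_{n+1}$ so that $\|\E(f|\Z_r(\Omega_{n+1}))\|$ is within $2^{-n}$ of its supremum over all extensions of $\Omega_n$.

Let $\Omega$ be generated by the $\Omega_n$. An extension $\Omega'$ of $\Omega$ extends every $\Omega_n$, so $\|\E(f|\Z_r(\Omega'))\|\le\|\E(f|\Z_r(\Omega))\|$ for each treated pair. Since $\Z_r(\Omega)\subset\Z_r(\Omega')$, the two conditional expectations are equal. The treated functions are dense in $L^2(\Omega)$.
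\end{proof}

An \emph{$r$-symmetry} of a system is an equivariant isomorphism $\varphi:\mc A\to\mc B$ between two sated subsystems that fixes $\Z_r(\mc A)$ pointwise. In that case $\Z_r(\mc B)=\varphi\Z_r(\mc A)=\Z_r(\mc A)$, so $\varphi^{-1}$ is also an $r$-symmetry. An $r$-symmetry of a system is an $r$-symmetry of each of its extensions.

\begin{lemma}\label{lem:forth}
Let $\varphi:\mc A\to\mc B$ be an $r$-symmetry of a sated system $\Omega$. In some sated extension of $\Omega$, the map $\varphi$ extends to an $r$-symmetry with domain $\Omega$.
\end{lemma}

\begin{proof}
Let $f\in L^\infty(\mc A)$. Since $\mc B$ and $\mc A$ are sated,
\[
\E(\varphi f|\Z_r(\Omega))=\E(\varphi f|\Z_r(\mc B))=\varphi\E(f|\Z_r(\mc A))=\E(f|\Z_r(\mc A))=\E(f|\Z_r(\Omega)).
\]
So $\int F\varphi f=\int Ff$ for every $F\in L^\infty(\Z_r(\Omega))$. Hence $\varphi$ extends to an equivariant isomorphism $\mc A\vee\Z_r(\Omega)\to\mc B\vee\Z_r(\Omega)$ that fixes $\Z_r(\Omega)$ pointwise. The amalgam along this isomorphism provides an $r$-symmetry $\psi:\Omega\to\psi\Omega$ extending $\varphi$. Now apply Lemma \ref{lem:sated} to the amalgam.
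\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
We construct sated extensions $\Omega_1\subset\Omega_2\subset\cdots$ of the given system. Each $\Omega_n$ carries a finite list of symmetries, and the first list is empty. We pass from $\Omega_n$ to $\Omega_{n+1}$ by finitely many extensions, as follows.

First, for each $0\le r\le n$, we form the amalgam of the current system along the identity map of $\Z_r(\Omega_n)$, and restrict the resulting embedding to $\Omega_n$. This gives an $r$-symmetry $S_{n,r}$ such that
\begin{equation}\label{eq:indcopy}
\langle S_{n,r}f,f\rangle=\|\E(f|\Z_r(\Omega_n))\|^2\qquad\text{for all }f\in L^2(\Omega_n).
\end{equation}
We add these maps to the list and pass to a sated extension. Second, we apply Lemma \ref{lem:forth} to each listed symmetry, and then to the inverse of the result. After this the domain and the range of every listed symmetry contain $\Omega_n$. The system reached is $\Omega_{n+1}$.

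Let $\Omega$ be generated by the $\Omega_n$. The successive extensions of $S_{n,r}$ define an equivariant automorphism of $\Omega$, which we denote by the same symbol. It fixes $\Z_r(\Omega_m)$ pointwise for every $m$, so it lies in $A_{r+1}$ by Lemma \ref{lem:Z}(ii). Let $G$ be the group generated by all the $S_{n,r}$.

Suppose that $f\in L^2(\Omega)$ is invariant under $G\cap A_{r+1}$. Apply \eqref{eq:indcopy} to $\E(f|\Omega_n)$ and let $n\to\infty$. The left side tends to $\|f\|^2$, and the right side tends to $\|\E(f|\Z_r(\Omega))\|^2$. Hence $f$ is $\Z_r(\Omega)$-measurable. The converse holds by the definition of $A_{r+1}$.
\end{proof}

\section{Proof of the main result}\label{sec:main}

\noindent It remains to produce the compact abelian groups. Fix a system and $r\ge-1$, and put $\Y=\Z_r$. For a bounded real function $h$ define operators $J_h:L^2(\Omega)\to L^2(\Y)$ and $K_h:L^2(\Omega)\to L^2(\Omega)$ by
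\[
J_hg=\E(\pi_0g\cdot\pi_1h|\Y),\qquad K_h=J_h^*J_h .
\]
We have $J_h^*F=\pi_0^*(F\pi_1h)$, and the ranges of $K_h$ and $J_h^*$ have the same closure. Therefore
\begin{equation}\label{eq:gen}
\Z_{r+1}\text{ is generated by the ranges of the operators }K_h .
\end{equation}
Moreover $c_n(g\cdot T_nh)=c_ng\cdot T_1c_nh$ converges in $L^2$ to $\pi_0g\cdot\pi_1h$. Since $c_n$ is unitary and commutes with $\E(\cdot|\Y)$, this gives
\begin{equation}\label{eq:K}
\langle K_hg,g'\rangle=\lim_{n\to\infty}\big\langle\E(g\,T_nh|\Y),\E(g'\,T_nh|\Y)\big\rangle .
\end{equation}

\begin{lemma}\label{lem:K}
The operator $K_h$ commutes with multiplication by $L^\infty(\Y)$, and with every equivariant $S\in A_1$.
\end{lemma}

\begin{proof}
The first claim is immediate from \eqref{eq:K}.

Next let $R$ be an automorphism that commutes with $T_n$ for all large $n$. If $R$ maps $\Z_r$ onto itself, then \eqref{eq:K} gives $RK_hR^{-1}=K_{Rh}$, so $R$ maps $\Z_{r+1}$ onto itself by \eqref{eq:gen}. By induction, $R$ maps every $\Z_r$ onto itself.

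This applies to $R=\partial S$. Indeed $T_{n+1}\pi_i=\pi_iT_n$, so \eqref{eq:partial} shows that $\partial S$ commutes with $T_2,T_3,\dots$. Hence $\partial S$ commutes with $\E(\cdot|\Y)$, and
\[
J_hSg=\E\big((\partial S)(\pi_0g\cdot\pi_1h)\,\big|\,\Y\big)=(\partial S)J_hg .
\]
As $\partial S$ is unitary, we get $S^{-1}K_hS=K_h$.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $\varepsilon>0$, and let $M$ be the spectral subspace of $K_h$ for $[\varepsilon,\infty)$. There is a countable partition of $\Omega$ into sets $E\in\Y$ such that each $1_EM$ is generated, as a closed $L^\infty(\Y)$-module, by finitely many functions $b_i$ with $\E(b_i\overline{b_j}|\Y)=\delta_{ij}1_E$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:K}, $M$ is a closed $L^\infty(\Y)$-module. Apply the Gram--Schmidt process to a dense sequence in $M$, using the conditional inner product $\E(g\overline{g'}|\Y)$. We obtain generators $b_1,b_2,\dots$ with $\E(b_i\overline{b_j}|\Y)=\delta_{ij}1_{E_i}$ for some sets $E_i\in\Y$. By \eqref{eq:K} and the conditional Bessel inequality, for every $m$ we have
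\[
\varepsilon\sum_{i\le m}\mb P(E_i)\le\sum_{i\le m}\langle K_hb_i,b_i\rangle=\lim_{n\to\infty}\sum_{i\le m}\|\E(b_i\,T_nh|\Y)\|^2\le\|h\|^2 .
\]
So almost every point lies in only finitely many $E_i$. Partition $\Omega$ according to this finite set of indices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:galois} to the system $(\Bo^V,\mu)$. Let $\Z_r=\Z_r(\Omega)$ and $G_r=G\cap A_r$. Statement (i) is in Lemma \ref{lem:Z}. Statement (iii) follows from Proposition \ref{prop:comm} and Theorem \ref{thm:galois}. Statement (iv) is Proposition \ref{prop:indep}.

To prove (ii), fix $r\ge0$ and put $\Y=\Z_r$ and $H=G_{r+1}$. The $H$-invariant sets are those in $\Y$. The group $H$ acts on $L^2(\Z_{r+1})$ by commuting operators, since
\[
[H,H]\le G_{2r+2}\le G_{r+2}.
\]
Let $\Lambda'$ be the group of $\Z_{r+1}$-measurable functions $\chi$ of modulus $1$ such that $S\chi/\chi$ is $\Y$-measurable for every $S\in H$. It is $\Gamma$-invariant because $H$ commutes with $\Gamma$.

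We claim that $\Lambda'$ and $\Y$ generate $\Z_{r+1}$. Take $M$, $E$ and the $b_i$ as in Lemma \ref{lem:rank}. Then $1_EM\subset L^2(\Z_{r+1})$, and $1_EM$ is $H$-invariant by Lemma \ref{lem:K}. Each $S\in H$ is $L^\infty(\Y)$-linear and preserves the conditional inner product. So $H$ acts on the $b_i$ through commuting $\Y$-measurable unitary matrices on $E$. A countable commuting family of unitary matrices is diagonalized by a single unitary matrix. The possible choices form a non-empty compact set, so one can be chosen as a Borel function of the family \cite[Theorem 18.18]{Ke}. We may therefore assume that $Sb_i=\lambda_{S,i}b_i$, where $\lambda_{S,i}$ is $\Y$-measurable and of modulus $1$. Then $|b_i|$ is $H$-invariant, hence $\Y$-measurable, and so $|b_i|=1_E$. Thus $b_i+1_{\Omega\setminus E}\in\Lambda'$. Letting $h$, $\varepsilon$ and $E$ vary and using \eqref{eq:gen}, we obtain the claim.

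Next let $\chi\in\Lambda'$ and $a=\E(\chi|\Y)$. For $S\in H$ we have $a=\E(S\chi|\Y)=(S\chi/\chi)\,a$. Hence $\chi1_{\{a\ne0\}}$ is $H$-invariant, so it is $\Y$-measurable and equals $a$. This shows that
\begin{equation}\label{eq:01}
|\E(\chi|\Y)|\in\{0,1\}\quad\text{almost surely.}
\end{equation}

By separability there is a countable $\Gamma$-invariant subgroup $\Lambda\le\Lambda'$ that generates $\Z_{r+1}$ together with $\Y$. Let $U$ be the compact dual group of $\Lambda$, with the dual action of $\Gamma$, and let $\xi(\omega)\in U$ be the character $\chi\mapsto\chi(\omega)$. Then $\xi$ is equivariant and $\Z_{r+1}=\Y\vee\sigma(\xi)$. By \eqref{eq:01}, almost surely all Fourier coefficients of the conditional law of $\xi$ have modulus $0$ or $1$. Those of modulus $1$ are indexed by a subgroup of $\Lambda$, and they form a character of that subgroup. This is the Fourier transform of the Haar measure on a coset of its annihilator.
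\end{proof}

\section{On the entropy of cube-exchangeable measures}\label{sec:gap}

\noindent In this section $|\cdot|_n$ is the Euclidean norm on $\mb R^{\db n}$, normalized so that the constant vector $1$ has norm $1$. For a real function $f\in L^2(\Omega)$ put $f^{(n)}=(T_vf)_{v\in\db n}$, so that $\E|f^{(n)}|_n^2=\|f\|^2$. Let $R_f(n,\varepsilon)$ be the least value of $\log|C|$ such that some $C$-valued random vector $y$ satisfies $\E|f^{(n)}-y|_n^2\le\varepsilon^2$. We call $f$ \emph{compressible} if for every $\varepsilon>0$ there is $c<2$ with $R_f(n,\varepsilon)\le c^n$ for all large $n$.

\begin{proposition}\label{prop:compress}
In every system, all real functions in $L^2(\Z_\infty)$ are compressible.
\end{proposition}

\begin{proof}
The compressible functions form a closed subspace that contains the constants and is closed under taking absolute values. It is therefore the real $L^2$-space of some $\sigma$-algebra $\mc E$. We show by induction that $\Z_r\subset\mc E$, the case $r=-1$ being trivial. It is enough to treat $f=\pi_0^*(F\pi_1h)$, where $F$ is compressible and $F,h$ take values in $[-1,1]$. Fix $0<\varepsilon<1$.

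We have $\|c_j^{-1}\pi_1h-T_jh\|=\|\pi_1h-T_1c_jh\|\to0$. So Lemma \ref{lem:face}(iii) shows that, for large $n$, the function
\[
f_n=\frac1n\sum_{j\le n}(c_j^{-1}F)(T_jh)
\]
satisfies $\|f-f_n\|\le\varepsilon$. Now $f_n^{(n)}=Wh^{(n)}$, where $W$ is the random matrix supported on the edges of $\db n$ with entries $W(v,v+e_j)=\frac1nT_vc_j^{-1}F$.

For $j\le n$ we have $T_vc_j^{-1}=c_j^{-1}T_{c_jv}$, and $c_j$ permutes $\db n$. So $(T_vc_j^{-1}F)_{v\in\db n}$ is distributed as a fixed rearrangement of $F^{(n)}$. Approximate each of these $n$ vectors as in the definition of $R_F$, and truncate the approximations to $[-1,1]$. This gives a random matrix $W'$ that is supported on the edges, has entries of modulus at most $1/n$, and takes at most $\exp(nR_F(n,\varepsilon))$ values. Since $|h|\le1$, Jensen's inequality gives $\E|(W-W')h^{(n)}|_n^2\le\varepsilon^2$.

In a closed walk of length $2t$ on $\db n$, the steps can be grouped in pairs with equal directions. There are at most $t^t$ ways to pair $2t$ steps. Hence
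\[
\operatorname{tr}\big((W'^{\mathsf T}W')^t\big)\le2^n(t/n)^t .
\]
Take $t=\lfloor\varepsilon^2n/2\rfloor$. Then at most $2^n(t/\varepsilon^2n)^t\le2^{n-t}$ singular values of $W'$ exceed $\varepsilon$. Both $h^{(n)}$ and $W'h^{(n)}$ have norm at most $1$. So $W'h^{(n)}$ is within $\varepsilon$ of the unit ball of a subspace that has dimension at most $2^{n-t}$ and depends only on $W'$. This ball has an $\varepsilon$-net of size at most $(3/\varepsilon)^{2^{n-t}}$. Adding the four errors, we obtain
\[
R_f(n,4\varepsilon)\le nR_F(n,\varepsilon)+2^{n-t}\log(3/\varepsilon)
\]
for large $n$. Thus $f$ is compressible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
The two statements are incompatible, and $R=R_{X_0}$. If $X_0$ is $\Z_\infty$-measurable, then (ii) holds by Proposition \ref{prop:compress}.

Otherwise $\eta=\frac12\E\operatorname{Var}(X_0|\Z_\infty)$ is positive. Put $N=2^n$ and $s=\frac1N\sum_{v\in\db n}\operatorname{Var}(X_v|\Z_\infty)$, so that $s\le1$ and $\E s=2\eta$. Fix $y\in[0,1]^{\db n}$. By Proposition \ref{prop:indep}, given $\Z_\infty$ the quantity $|X_0^{(n)}-y|_n^2$ is an average of $N$ independent variables in $[0,1]$, and its mean is at least $s$. By Hoeffding's inequality, it is less than $s-\eta$ with probability at most $e^{-2\eta^2N}$. So every $C\subset[0,1]^{\db n}$ with $|C|\le e^{\eta^2N}$ satisfies
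\[
\E\min_{y\in C}|X_0^{(n)}-y|_n^2\ge\eta-e^{-\eta^2N}.
\]
Truncating coordinates to $[0,1]$ can only reduce the distance to $X_0^{(n)}$, so the same bound holds for $C\subset\mb R^{\db n}$. Hence (i) holds with $\varepsilon^2=\eta/2$ and $a=\eta^2$.
\end{proof}

\section{On representing cube-exchangeability with independent layers}\label{sec:austin}

\noindent Let $\Gamma=\Aut(V)$, and let $g$ be as in Theorem \ref{thm:austin}. We regard the characters of $U^V$ as functions on the system generated by $g$, where they span a dense subspace of $L^2$. Let $L$ be the set of characters whose translates span a finite-dimensional subspace of $L^2$. It is a translation-invariant group.

\begin{lemma}\label{lem:L}
Every character $\chi$ with $\E\chi\ne0$ belongs to $L$.
\end{lemma}

\begin{proof}
In the coordinates \eqref{eq:mob} we have $\chi=\prod_\alpha\chi_\alpha(u_\alpha)$, where the $\chi_\alpha$ are characters of $U$ and all but finitely many are trivial. Let $\chi_k$ be the part of this product with $|\alpha|=k$. By independence $\E\chi=\prod_k\E\chi_k$, so $\E\chi_k\ne0$ for every $k$.

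Fix $i$. The operator $T_i$ sends $u_\alpha$ to $-u_\alpha$ if $i\in\alpha$, and to $u_\alpha+u_{\alpha\cup\{i\}}$ otherwise. Let $\chi_k'$ be obtained from $\chi_k$ by inverting the factors with $i\in\alpha$. Then
\[
T_i\chi_k=\chi_k'\psi_k,\qquad T_i\chi_k'=\chi_k\psi_k,\qquad\text{where }\psi_k=\prod_{|\alpha|=k,\ i\notin\alpha}\chi_\alpha(u_{\alpha\cup\{i\}}).
\]
The function $\psi_k$ depends only on $u^{(k+1)}$. Invariance and independence give $\E\chi_k=\E\chi_k\,(\E\psi_k)^2$, so $\psi_k$ is almost surely constant. Thus $T_i\chi$ is a constant multiple of $\prod_k\chi_k'$, which again has non-zero mean. By iteration, every translate of $\chi$ is a constant multiple of one of the finitely many characters $\prod_\alpha\chi_\alpha(u_\alpha)^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:austin}]
Suppose that $X_v=f(g_v)$ is the Gaussian field of Example \ref{ex:gauss}, and let $\mc L=\sigma(L)$. The covariance of $X$ tends to $0$ with the distance. So for every function $F\in L^2(\sigma(X))$ of mean zero, $T_vF\to0$ weakly as $|v|\to\infty$. For $\lambda\in L$ the translates $T_v\lambda$ stay in a compact set, and so $\langle F,\lambda\rangle=\langle T_vF,T_v\lambda\rangle\to0$. Hence $X$ is independent of $\mc L$.

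Choose a character $\chi$ with $\langle X_0,\chi\rangle\ne0$. Since $QX_0=\rho X_0$, we have $Q\chi\ne0$. So there is a character $\chi'$ with $\langle T_j\chi,\chi'\rangle\ne0$ for all large $j$, and Lemma \ref{lem:L} gives $T_j\chi\in\chi'L$ for these $j$. The subgroup $V'=\{v:T_v\chi\in\chi L\}$ therefore contains $e_j+e_{j'}$ for all large $j,j'$.

Put $a_v=\E(X_v\overline\chi|\mc L)$. Then $\|a_0\|>0$. For $v\in V'$ we have $T_va_0=\overline\lambda a_v$ with $\lambda=T_v\chi/\chi\in L$, so $\|a_v\|=\|a_0\|$. Given $m$, choose $v^1,\dots,v^m\in V'$ so far apart that the covariance matrix of the variables $X_{v^i}$ has operator norm at most $2$. By independence, this is also their conditional Gram matrix given $\mc L$. Since $|\chi|=1$, Bessel's inequality yields $\sum_i|a_{v^i}|^2\le2$ almost surely. Thus $m\|a_0\|^2\le2$ for every $m$, a contradiction.
\end{proof}

\end{document}
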